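# Itô's formula for Lipschitz functions of multidimensional semimartingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any semimartingale in $\mathbb R^d$ and let $f$ be locally Lipschitz. We prove that $f$ is differentiable at $X_t$ in the directions in which $X$ diffuses, for almost every $t$ with respect to the continuous quadratic variation. Consequently $f(X)$ is a Dirichlet process whose martingale part is given by the usual chain rule. No ellipticity, Markov property or regularity of the characteristics is assumed. For Itô semimartingales we obtain the weak Dirichlet decomposition of $f(t,X_t)$ when $f$ is only continuous in $t$ and Lipschitz in $x$. These results remain true after adding to $X$ an adapted process of finite $p$-variation with $p<2$, and they fail for $p=2$.

## 1. Introduction

### 1.1. Setting

We work on $[0,T]$, under the usual conditions. For a partition $\pi=(t_i)$ put
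$$[U,V]^\pi_t=\sum_i (U_{t_{i+1}\wedge t}-U_{t_i\wedge t})(V_{t_{i+1}\wedge t}-V_{t_i\wedge t}).$$
The covariation $[U,V]$ is the limit of these sums, uniformly in $t$ in probability, as the mesh $|\pi|$ tends to $0$. Partitions may consist of stopping times, in which case $|\pi|$ is the essential supremum of the largest step.

Let $Y$ be the sum of a continuous local martingale and a càdlàg adapted process $V$. Then $Y$ is a *Dirichlet process* if $[V,V]_t=\sum_{s\le t}(\Delta V_s)^2$. It is a *weak Dirichlet process* if $[V,N]=0$ for every continuous local martingale $N$.

A *Young semimartingale* is a process $X=S+A$ in $\mathbb R^d$, where $S$ is a càdlàg semimartingale and $A$ is càdlàg, adapted and of finite $p$-variation for some $p<2$. Its continuous martingale part is $X^c:=S^c$. By Lemma 4.1 below, $X^c$ does not depend on the decomposition.

A *clock* for $X$ is a continuous adapted nondecreasing process $K$ with $K_0=0$ and
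$$\langle X^{c,i},X^{c,j}\rangle=\int c^{ij}\,dK,$$
where $c$ is predictable and positive semidefinite. One can always take $K=\operatorname{tr}\langle X^c\rangle$.

Let $\gamma$ be a positive semidefinite matrix and $P$ the orthogonal projection onto its range. We say that $f$ is *differentiable at $x$ along $\gamma$* if $h\mapsto f(x+Ph)$ is differentiable at $0$. We write $\nabla^\gamma f(x)$ for the gradient of this map at $0$, and set $\nabla^\gamma f(x)=0$ when it does not exist. For a Borel function $f(s,x)$ that is continuous in $x$, the set of differentiability and the gradient are Borel in $(\gamma,s,x)$, because rational $h$ suffice.

### 1.2. Known results

Coquet, Jakubowski, Mémin and Słomiński [CJMS, Theorem 3.2] proved that $C^1$ functions with bounded derivative preserve weak Dirichlet processes of finite energy, and identified the martingale part. Gozzi and Russo [GR] and Bandini and Russo [BR1, BR2] treated $f\in C^{0,1}([0,T]\times\mathbb R^d)$, which requires a continuous spatial gradient. One motivation is stochastic control, where value functions of degenerate problems are typically only Lipschitz in $x$.

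For $d=1$, Lowther [Lo, Theorem 1.2] proved that locally Lipschitz functions of semimartingales are Dirichlet processes. His time-dependent result [Lo, Theorem 1.4] requires one-sided derivatives in $x$ everywhere and locally integrable variation in $t$. Further one-dimensional results are in [Be, Ke].

For $d\ge2$, the results I know below $C^1$ restrict either the function or the process. They cover:

- convex functions [Bo];
- symmetric Markov processes [FOT];
- Brownian motion and smooth nondegenerate martingales [FP, MN];
- functions satisfying a path-dependent approximation condition [AC].

When $c$ is invertible, Krylov's estimate [Kr] allows the use of Rademacher's theorem. In general $X$ may live on a Lebesgue null set on which $f$ is nowhere differentiable, while the range of $c_t$ is random and merely measurable.

### 1.3. New results

**Theorem A (Rademacher's theorem along a process).** *Let $X$ be a Young semimartingale with clock $K$. Let $f:[0,\infty)\times\mathbb R^d\to\mathbb R$ be Borel, with $f(s,\cdot)$ locally Lipschitz for each $s$. Almost surely, for $dK$-almost every $t$, the function $f(K_t,\cdot)$ is differentiable at $X_t$ along $c_t$.*

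**Theorem B (Itô's formula).** *Let $X$ be a Young semimartingale and let $f:\mathbb R^d\to\mathbb R$ be locally Lipschitz. Then $f(X)$ is a Dirichlet process:*
$$f(X_t)=f(X_0)+\int_0^t\nabla^{c_s}f(X_{s-})\cdot dX^c_s+V_t,\qquad [V,V]_t=\sum_{s\le t}(\Delta V_s)^2 .$$
*If $g$ is also locally Lipschitz, then*
$$[f(X),g(X)]_t=\int_0^t\nabla^{c_s}f(X_s)\cdot c_s\nabla^{c_s}g(X_s)\,dK_s+\sum_{s\le t}\Delta f(X)_s\,\Delta g(X)_s .$$

**Corollary.** *Let $X$ be a semimartingale and let $u$ have a locally Lipschitz gradient. Then the classical Itô formula holds for $u(X)$, with second-order term $\frac12\int\operatorname{tr}(c\,D^2_cu(X))\,dK$. Here $D_c^2u$ is the matrix with columns $\nabla^c\partial_ju$.*

**Theorem C (time-dependent functions).** *Let $X$ be a Young semimartingale with $d\langle X^c\rangle_t=c_t\,dt$. Let $f:[0,T]\times\mathbb R^d\to\mathbb R$ be continuous, and locally Lipschitz in $x$ uniformly in $t$. Then $f(t,X_t)$ is a weak Dirichlet process:*
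$$f(t,X_t)=f(0,X_0)+\int_0^t\nabla^{c_s}f(s,X_{s-})\cdot dX^c_s+V_t,$$
*with $[V,N]=0$ for every continuous local martingale $N$. This holds along deterministic partitions, and also for the covariation by regularization used in [GR, BR1, BR2].*

In particular, if $f(t,X_t)$ is a semimartingale, the stochastic integral above is its continuous martingale part. So whenever a price or a solution of a backward SDE has this form, its integrand against $X^c$ is a true directional derivative of $f$.

Suppose also that $f$ is globally Lipschitz in $x$ and $\sum|\Delta X|^2$ is locally integrable. Moving the compensated jumps of $f(t,X_t)$ from $V$ to the martingale part leaves a predictable remainder. This is the natural decomposition of [CJMS].

The condition $p<2$ is sharp, and $C^1$ cannot be replaced by Lipschitz in [CJMS, Theorem 3.2].

**Theorem D.** *Let $B$ be a real Brownian motion on $[0,1]$. There is an adapted process $A$ with $|A_t-A_s|=o(|t-s|^{1/2})$, uniformly in $\omega$, with the following property. For every sequence of deterministic partitions $\pi_l$ with $|\pi_l|\to0$, there is a Lipschitz function $f$ such that $[f(B+A),B]_1^{\pi_l}$ does not converge in probability.*

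### 1.4. Tools and credits

Besides textbook material, we use two published theorems.

**(MA)** [Li; see also CL]. *If $\rho>0$ is smooth on $\mathbb R^n/\mathbb Z^n$ and $\int\rho=1$, there is a unique smooth periodic $u$ with $\int u=0$, $I+D^2u>0$ and $\det(I+D^2u)=\rho$.*

**(AM)** [AM, Theorem 1.1(i) and Section 5]. *Let $\lambda$ be a Radon measure on $\mathbb R^n$. Let $\tau$ be a bounded Borel field of positive semidefinite matrices with $\operatorname{div}(\tau\lambda)=0$. Then every locally Lipschitz $F$ is differentiable along $\tau(z)$ at $\lambda$-almost every $z$, and $\operatorname{div}(F\tau\lambda)=(\tau\nabla^\tau F)\lambda$.*

To obtain this form from [AM], apply the results there on normal currents to the columns of $\tau\lambda$ multiplied by cutoff functions.

The main step is to construct a divergence-free matrix measure whose range contains that of $c$. It is a limit of cofactor matrices of the optimal transport maps from the mollified law of the process to Lebesgue measure.

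Combining Itô's formula with a Monge–Ampère equation goes back to Krylov [Kr]. Related uses of transport maps appear in the work of Serre [Se] and Fathi [Fa]. The structure theory of Lipschitz functions was applied to Dirichlet forms by Eriksson-Bique and Murugan [EM]. The expansion at an intermediate time in Lemma 4.2 follows Lowther [Lo].

## 2. A degenerate Krylov estimate

Fix $L>0$ and let $\mathbb T_L=(\mathbb R/L\mathbb Z)\times(\mathbb R^n/\mathbb Z^n)$, with variables $(s,z)$. The operators $\nabla$, $D^2$ and $\operatorname{div}$ act on $z$.

Call $u\in C^\infty(\mathbb T_L)$ *admissible* if $I+D^2u\ge0$. On each coordinate circle, $\partial_{z_i}u$ vanishes somewhere and has derivative at least $-1$. Hence
$$|\partial_{z_i}u|\le1,\qquad \operatorname{osc}u(s,\cdot)\le n.\tag{2.1}$$

**Proposition 2.1.** *Let $(E,m)$ be a finite measure space. Let $s:E\to[0,L]$ and $z:E\to\mathbb R^n$ be measurable, and let $c$ be an integrable field of positive semidefinite $n\times n$ matrices on $E$. Assume that the image of $m$ under $s$ is Lebesgue measure, and that*
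$$\int_E\big[2\,\partial_su(s,z)+c:(I+D^2u(s,z))\big]\,dm\le\Gamma<\infty\tag{H}$$
*for every admissible $u$. Then the following hold.*

*(a) There is a positive semidefinite matrix measure $\Lambda$ on $\mathbb T_L$, with $\operatorname{div}\Lambda=0$ and $s$-marginal $I\,ds$, such that for every bounded Borel $v:\mathbb T_L\to\mathbb R^n$,*
$$\int_E|c^{1/2}v(s,z)|\,dm\le\Big(\Gamma\int v\otimes v:d\Lambda\Big)^{1/2}.\tag{2.2}$$

*(b) If $F:[0,L]\times\mathbb R^n\to\mathbb R$ is Borel and locally Lipschitz in $z$, then $F(s,\cdot)$ is differentiable at $z$ along $c$, $m$-almost everywhere.*

*(c) If such functions $F_k$ have a common Lipschitz constant in $z$ and tend to $0$ uniformly, then $\int\nabla^cF_k(s,z)\cdot\beta\,dm\to0$ for every $\beta\in L^1(m;\mathbb R^n)$.*

*Proof of (a).* Let $\mu$ and $\mathsf C$ be the images of $m$ and $c\,m$ on $\mathbb T_L$ under $(s,z)$. Let $\chi_\varepsilon$ be the heat kernel of $\mathbb T_L$, and put $\rho=\mu*\chi_\varepsilon$ and $\mathsf C_\varepsilon=\mathsf C*\chi_\varepsilon$. Then $\rho$ is smooth and positive, and $\int\rho(s,z)\,dz=1$ for each $s$. Convolution preserves admissibility, so (H) gives
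$$\int_{\mathbb T_L}\big[2\rho\,\partial_su+\mathsf C_\varepsilon:(I+D^2u)\big]\le\Gamma\tag{2.3}$$
for every admissible $u$.

Let $u(s,\cdot)$ be the solution given by (MA) for $\rho(s,\cdot)$, and put $G=I+D^2u$. By the Piola identity, $\operatorname{div}\operatorname{cof}G=0$. The linearized operator $\varphi\mapsto\operatorname{div}(\operatorname{cof}G\,\nabla\varphi)$ is therefore invertible between Hölder spaces of mean-zero functions. The implicit function theorem and uniqueness show that $u$ is smooth on $\mathbb T_L$. So $u$ is admissible.

For this $u$ the first term in (2.3) vanishes. To see this, put $G_\theta=I+\theta D^2u$ and consider the Monge–Ampère energy
$$\mathcal E(s)=\int_0^1\!\!\int u\det G_\theta\,dz\,d\theta .$$
Since $\operatorname{cof}G_\theta$ is divergence-free, two integrations by parts give
$$\begin{aligned}\mathcal E'(s)&=\int_0^1\!\!\int\partial_su\,\big(\det G_\theta+\theta\operatorname{cof}G_\theta:D^2u\big)\,dz\,d\theta\\&=\int_0^1\!\!\int\partial_su\;\partial_\theta(\theta\det G_\theta)\,dz\,d\theta=\int\rho\,\partial_su\,dz .\end{aligned}$$
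As $\mathcal E$ is $L$-periodic, (2.3) becomes
$$\int_{\mathbb T_L}\mathsf C_\varepsilon:G\le\Gamma.\tag{2.4}$$

Put $\Lambda_\varepsilon=\operatorname{cof}G=\rho\,G^{-1}$. It is positive definite and divergence-free, so $\int D^2u\,\Lambda_\varepsilon\,dz=0$. Integrating the identity $G\Lambda_\varepsilon=\rho I$ therefore gives $\int\Lambda_\varepsilon\,dz=I$. Along a sequence $\varepsilon\to0$, the measures $\Lambda_\varepsilon\,ds\,dz$ converge weakly to a positive semidefinite, divergence-free $\Lambda$ with $s$-marginal $I\,ds$.

Let $h:E\to\mathbb R^n$ be measurable with $|h|\le1$. Let $J$ be the image of $c^{1/2}h\,m$ on $\mathbb T_L$, and put $J_\varepsilon=J*\chi_\varepsilon$. At each point of $\mathbb T_L$, the Cauchy–Schwarz inequality in the convolution gives
$$|G^{1/2}J_\varepsilon|^2\le\rho\;\mathsf C_\varepsilon:G.$$
Hence
$$|v\cdot J_\varepsilon|\le|G^{-1/2}v|\,|G^{1/2}J_\varepsilon|\le(v\cdot\Lambda_\varepsilon v)^{1/2}(\mathsf C_\varepsilon:G)^{1/2}.$$
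For continuous $v$, integrate, use (2.4) and pass to the limit:
$$\Big|\int v\cdot dJ\Big|\le\Big(\Gamma\int v\otimes v:d\Lambda\Big)^{1/2}.$$
This extends to bounded Borel $v$ by density in $L^2(|J|+\operatorname{tr}\Lambda)$. Now take $h=c^{1/2}v/|c^{1/2}v|$, with $0/0=0$. This gives (2.2).

*Proof of (b).* Put $\lambda=\mu+\operatorname{tr}\Lambda$ and write $\Lambda=\tau\lambda$. Apply (2.2) to the columns of the orthogonal projection onto $\ker\tau$. The right side vanishes, so
$$\operatorname{range}c\subset\operatorname{range}\tau(s,z)\qquad m\text{-a.e.}\tag{2.5}$$

The $s$-marginal of $\lambda$ is $(n+1)\,ds$, so $\lambda=\lambda_s\,ds$. Testing against a countable dense family of functions shows that $\operatorname{div}(\tau(s,\cdot)\lambda_s)=0$ for almost every $s$.

Extend $\lambda$ and $\tau$ periodically to $[0,L]\times\mathbb R^n$. By (AM) and Fubini's theorem, $F$ is differentiable in $z$ along $\tau$, $\lambda$-almost everywhere. The image of $m$ on $[0,L]\times\mathbb R^n$ is at most $\lambda$. Together with (2.5), this proves (b).

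*Proof of (c).* By (AM), for $\varphi\in C_c^\infty((0,L)\times\mathbb R^n;\mathbb R^n)$,
$$\int\nabla^\tau F_k\cdot\tau\varphi\,d\lambda=-\int F_k\,\tau:\nabla\varphi\,d\lambda\longrightarrow0.$$
Thus every weak\* limit point of the bounded sequence $\nabla^\tau F_k$ in $L^\infty(\lambda)$ takes values in $\ker\tau$. It also takes values in the range of $\tau$, so it is $0$.

Let $P$ be the projection onto the range of $c$. By (2.5), $\nabla^cF_k\cdot\beta=\nabla^\tau F_k\cdot P\beta$ holds $m$-almost everywhere. The image of $P\beta\,m$ has a density in $L^1(\lambda)$, and (c) follows. ∎

## 3. Proof of Theorem A

### 3.1. Reductions

We may assume $1<p<2$. Write $\|A\|_p$ for the $p$-variation norm and $\operatorname{Var}$ for total variation. Call $X$ *reduced* if:

- $S=S_0+M+B$, where $M$ is an $L^2$ martingale and $\operatorname{Var}(B)\in L^2$;
- $\operatorname{tr}\langle X^c\rangle_T$ and $\|A\|_p$ are bounded.

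Every semimartingale is prelocally in $\mathcal H^2$ [Pr, Chapter IV]. So there are stopping times $T'$, with $\mathbb P(T'\le T)$ arbitrarily small, such that $X^{T'-}$ is reduced and $K^{T'}$ is bounded. It therefore suffices to prove Theorems A, B and C for reduced $X$ and bounded $K$.

In this section we also assume that $K_T$ equals a constant $L>0$. To arrange this, add a time interval on which $X$ is constant, $c=0$, and $K$ increases linearly to its upper bound.

Along with Theorem A we prove the following. If Borel functions $F_k$ have a common Lipschitz constant in $x$ and tend to $0$ uniformly, then for every bounded measurable process $\beta$,
$$\mathbb E\int_0^T\nabla^{c_t}F_k(K_t,X_t)\cdot\beta_t\,dK_t\longrightarrow0.\tag{3.1}$$

### 3.2. Semimartingales

Suppose $A=0$. Take $n=d$, $E=\Omega\times[0,T]$, $m=\mathbb P(d\omega)\,dK_t$, $s=K_t$ and $z=S_t$.

Apply Itô's formula to $u(K_t,S_t)$ for an admissible $u$. By periodicity in $s$ and (2.1), the total increment is at most $d$. Each jump term is at least $-\frac12|\Delta S_t|^2$. Taking expectations gives (H) with
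$$\Gamma=2d+2\sqrt d\;\mathbb E\operatorname{Var}(B)+\mathbb E\operatorname{tr}[S,S]_T .$$
Proposition 2.1 now gives Theorem A and (3.1).

### 3.3. A lifting lemma

When $A\neq0$, we cannot control $\int\nabla u(X)\,dA$ uniformly over admissible $u$. We add variables and average $u$ over a Cantor set lying on a Lipschitz graph. The averaging makes gradients of convex functions behave as if they were Hölder continuous.

**Lemma 3.1.** *Let $0<\alpha<1$. There are $n>d$, constants $b>1$, $\eta>0$ and $C$, and a Lipschitz map $w:\mathbb R^{n-d}\to\mathbb R^d$ with the following property.*

*To each sequence $\mathbf a=(a^j)_{j\ge0}$ in $\mathbb R^d$ with $|a^j|\le\eta b^{-j}$, one can assign a probability measure $\nu_{\mathbf a}$ on the graph $\{(w(\xi),\xi)\}\subset\mathbb R^n$. The assignment is weakly continuous for the product topology. For every admissible $u$, the function*
$$\Phi(s,x,\mathbf a)=\int u\Big(s,\big(x+\textstyle\sum_ja^j,\,0\big)+y\Big)\,\nu_{\mathbf a}(dy)$$
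*satisfies*
$$|\Phi(s,x,\mathbf a)-\Phi(s,x,\tilde{\mathbf a})|\le C\sum_jb^{-j\alpha}|a^j-\tilde a^j|.\tag{3.2}$$

*Proof.* **Step 1: convex functions.** Let $\psi$ be smooth and convex on $\mathbb R^n$. Put $Q(z,r)=z+[-r,r]^n$ and $\omega(z,r)=\operatorname{diam}\nabla\psi(Q(z,2r))$. Then
$$\omega(z,r)\le C_nr^{1-n}\int_{Q(z,4r)}\Delta\psi,\qquad\int_{Q(z,2r)}\Delta\psi\le C_nr^{n-1}\omega(z,r).$$

The second inequality is the divergence theorem. For the first, use Poincaré's inequality twice and $|D^2\psi|\le\Delta\psi$ to find an affine $\ell$ with
$$\int_{Q(z,4r)}|\psi-\ell|\le C_nr^2\int_{Q(z,4r)}\Delta\psi .$$
Then apply the interior gradient estimate for convex functions [EG, §6.3] to $\psi-\ell$.

Let $N\ge4$ and $\mathcal D=\{0,\dots,N-1\}^n$. The cubes $Q(z+rk/N,4r/N)$, $k\in\mathcal D$, lie in $Q(z,2r)$ and overlap at most $9^n$ times. So, with a new constant $C_n$ independent of $N$,
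$$N^{-n}\sum_{k\in\mathcal D}\omega\Big(z+\frac{rk}N,\frac rN\Big)\le\frac{C_n}N\,\omega(z,r).\tag{3.3}$$

**Step 2: the Cantor set.** Choose an integer $q$ with $q>\alpha(q+1)$, and put $n=d+dq$. For an integer $M\ge4$ put $N=M^q$ and $b=3NM$. Fix $M$ so large that $2C_n/N\le b^{-\alpha}$.

Write $k=(k',k'')$ according to $\mathbb R^n=\mathbb R^d\times\mathbb R^{dq}$. Let $\phi(k')\in\{0,\dots,M-1\}^{dq}$ list the base-$M$ digits of the coordinates of $k'$. Put
$$\zeta(k)=\frac1N\Big(k',\,k''+\frac{\phi(k')}M\Big)\in[0,1)^n .$$
The second component of $\zeta(k)$ lies in $(NM)^{-1}\mathbb Z^{dq}$ and determines $k$.

For a sequence $(k_j)$ in $\mathcal D$, set
$$\Theta=\sum_{i\ge0}b^{-i}\zeta(k_i),\qquad\Theta_j=\sum_{i<j}b^{-i}\zeta(k_i).$$
Suppose two sequences first differ at index $j$. In the sup norm, the first components of the corresponding points $\Theta$ differ by at most $2b^{-j}$. Their second components differ by at least
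$$b^{-j}\Big(\frac1{NM}-\frac1{b-1}\Big)\ge\frac{b^{-j}}{2NM}.$$
So all the points $\Theta$ lie on the graph of one Lipschitz map $w$, which we extend to $\mathbb R^{dq}$.

**Step 3: the measures.** Let $\bar\zeta$ and $\Sigma$ be the mean and covariance of $\zeta$ under the uniform law on $\mathcal D$. The points $\zeta(k)$ lie in no hyperplane, so $\Sigma$ is invertible. For $e\in\mathbb R^d$ put
$$p_e(k)=N^{-n}\big(1-(e,0)\cdot\Sigma^{-1}(\zeta(k)-\bar\zeta)\big).$$
Choose $\eta$ so that $0\le p_e\le2N^{-n}$ for $|e|\le\eta$. Then $p_e$ is a probability under which $\zeta$ has mean $\bar\zeta-(e,0)$.

Let $\nu_{\mathbf a}$ be the law of $\Theta$ when the $k_j$ are independent with laws $p_{b^ja^j}$. It is weakly continuous in $\mathbf a$.

Fix $s$ and apply Step 1 to $\psi=u(s,\cdot)+|z|^2/2$. With $r=b^{-j}$ we have
$$Q(\Theta_{j+1},2r/b)\subset Q(\Theta_j+rk_j/N,\,2r/N).$$
Also $\omega(z,1)\le C$ by (2.1). Using (3.3) and $p_e\le 2N^{-n}$, induction on $j$ gives
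$$\mathbb E\,\omega(z+\Theta_j,b^{-j})\le C(2C_n/N)^j\le Cb^{-j\alpha}.\tag{3.4}$$

**Step 4: the derivative in $a^j$.** Put $z=(x+\sum_ia^i,0)$. Let $\Theta^k$ be $\Theta$ with $k_j$ replaced by $k$. The derivative of $\Phi$ with respect to $a^j$ in a unit direction $e$ is
$$\mathbb E\Big[(e,0)\cdot\nabla u(z+\Theta)+\sum_kp'(k)\,u(z+\Theta^k)\Big],$$
where
$$\sum_kp'(k)=0,\qquad\sum_kp'(k)\,b^{-j}\zeta(k)=-(e,0),\qquad\sum_k|p'(k)|\le Cb^j.$$

The expression in brackets vanishes when $u$ is affine. We may therefore subtract from $u$ its tangent affine function at $z+\Theta_j$. All the points involved lie in $Q(z+\Theta_j,2b^{-j})$. So the bracket is bounded in absolute value by $C\big(\omega(z+\Theta_j,b^{-j})+b^{-j}\big)$.

By (3.4), the derivative is bounded by $Cb^{-j\alpha}$. Changing one $a^j$ at a time and using continuity in $\mathbf a$ gives (3.2). ∎

### 3.4. The general case

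Fix $\alpha\in(p-1,1)$, apply Lemma 3.1, and put $\varepsilon_j=\eta b^{-j}/2$. Let $A^j$ be the step process that starts at $A_0$ and is reset to the current value of $A$ whenever its distance from $A$ exceeds $\varepsilon_j$. Then $|A^j-A|\le\varepsilon_j$. Every jump of $A^j$ has size at least $\varepsilon_j$, so $\operatorname{Var}(A^j)\le\varepsilon_j^{1-p}\|A\|_p^p$.

Put $a^j=A^{j+1}-A^j$ and $\tilde S=S+A^0$. Then
$$X=\tilde S+\sum_ja^j,\qquad|a^j|\le\eta b^{-j},\qquad\sum_jb^{-j\alpha}\operatorname{Var}(a^j)\le C.\tag{3.5}$$

We apply Proposition 2.1 on $E=\Omega\times[0,T]\times\mathbb R^n$ with
$$m=\mathbb P(d\omega)\,dK_t\,\nu_{\mathbf a_t}(dy),\qquad s=K_t,\qquad z=(X_t,0)+y,$$
and with the matrix $c_t\oplus0$. The left side of (H) equals
$$\mathbb E\int_0^T\big[2\,\partial_s\Phi+c_t:(I+D^2_x\Phi)\big](K_t,\tilde S_t,\mathbf a_t)\,dK_t.\tag{3.6}$$

To bound it, first replace $\mathbf a$ by $(a^0,\dots,a^J,0,\dots)$, which is a step process with finitely many jumps. Apply Itô's formula to $\Phi(K_t,\tilde S_t,\mathbf a_t)$. We have $|\nabla_x\Phi|\le\sqrt d$ and $D_x^2\Phi\ge-I$, and the total increment is at most $n$.

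The computation of §3.2 therefore applies, with one additional sum coming from the jumps of $\mathbf a$. By (3.2) and (3.5), that sum is bounded independently of $u$ and $J$. Letting $J\to\infty$, weak continuity and dominated convergence bound (3.6) independently of $u$. So (H) holds.

Given $f$, put $\hat f(s,x,\xi)=f(s,x-w(\xi))$. Since $y$ lies on the graph of $w$,
$$\hat f\big(s,z+(h,0)\big)=f(K_t,X_t+h)\qquad\text{for all }h\in\mathbb R^d.$$
Proposition 2.1(b) applied to $\hat f$ gives Theorem A. Part (c) applied to $\hat F_k$ gives (3.1). ∎

## 4. Proof of Theorem B and the Corollary

Let $X$ be reduced, and put $Z=X-X^c$. For a partition $\pi$ write
$$I_i=[t_i,t_{i+1}],\qquad\Delta_iU=U_{t_{i+1}}-U_{t_i},\qquad U_i^*=\sup_{t\in I_i}|U_t-U_{t_i}|.$$

Call $i$ *$\delta$-small* if neither $S$ nor $A$ has a jump larger than $\delta$ in $(t_i,t_{i+1}]$. Write $\sum^\delta$ for sums over such $i$. The number of other indices is bounded by a finite random variable independent of $\pi$. On each path, for fine enough $\pi$, we have $S_i^*,A_i^*\le2\delta$ for all $\delta$-small $i$.

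For an array $\xi=(\xi_i^\pi)$ put
$$[\![\xi]\!]=\lim_{\delta\downarrow0}\limsup_{|\pi|\to0}\Big(\mathbb E\big[1\wedge\textstyle\sum^\delta\xi_i^2\big]\Big)^{1/2}.$$
This quantity is subadditive. For an $L^2$ martingale $M$ null at $0$, Doob's inequality gives
$$\mathbb E\sum_i(M_i^*)^2\le4\,\mathbb E|M_T|^2.\tag{4.1}$$

**Lemma 4.1.** *We have $[\![Z^*]\!]=0$ and $\sup_\pi\mathbb E\sum_i|\Delta_iZ|^2<\infty$.*

*Proof.* The second claim is immediate because $X$ is reduced.

For fine $\pi$, we have $\sum^\delta(A_i^*)^2\le(2\delta)^{2-p}\|A\|_p^p$.

Remove from $S-S_0-S^c$ its jumps larger than $\delta$, and let $M^\delta+B^\delta$ be the canonical decomposition of the result. The jumps of $B^\delta$ are the predictable projections of the remaining jumps. Hence $\mathbb E|M_T^\delta|^2$ and $\mathbb E\sum|\Delta B^\delta|^2$ are both at most $\mathbb E\sum|\Delta S|^21_{\{|\Delta S|\le\delta\}}$, which tends to $0$ with $\delta$.

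Use (4.1) for $M^\delta$. For $B^\delta$, use the pathwise bound $\limsup_{|\pi|\to0}\sum_i((B^\delta)^*_i)^2\le\sum|\Delta B^\delta|^2$, valid for functions of finite variation. ∎

By a cutoff and a normalization, assume that $f$ is $1$-Lipschitz. The assertions do not depend on the clock, so take $K=\operatorname{tr}\langle X^c\rangle$, with $\operatorname{tr}c\le1$. Put
$$m=\mathbb P(d\omega)\,dK_t,\qquad H_t=\nabla^{c_t}f(X_{t-}),\qquad N=\int H\cdot dX^c.$$

**Lemma 4.2.** *The array*
$$R_i=\sup_{t\in I_i,\ 0\le\theta\le1}\big|f\big(X_{t_i}+\theta(X_t-X_{t_i})\big)-f(X_{t_i})-\theta(N_t-N_{t_i})\big|$$
*satisfies $[\![R]\!]=0$.*

*Proof.* Let $P_t$ be the projection onto the range of $c_t$, and put $Q_t=I-P_t$. Then $\int Q\,dX^c=0$.

Fix $0<\varepsilon<1$. Choose continuous adapted processes $H'$ and $Q'$, bounded by $\sqrt d$, with
$$\int\big(|H-H'|^2+|Q-Q'|^2\big)\,dm\le\varepsilon^4 .$$
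For $r>0$, let $\mathcal G$ be the predictable set on which $|H-H'|\le\varepsilon$, $|Q-Q'|\le\varepsilon$, and
$$|f(X_{t-}+P_th)-f(X_{t-})-H_t\cdot h|\le\varepsilon|h|\qquad\text{for all }|h|\le r.$$
Since $X_{t-}=X_t$ holds $m$-almost everywhere, Theorem A and Chebyshev's inequality give an $r$ with $m(\mathcal G^c)\le2\varepsilon^2$.

Let $H^\pi$ and $Q^\pi$ equal $H'_{t_i}$ and $Q'_{t_i}$ on $(t_i,t_{i+1}]$. Define
$$M^1=\int1_{\mathcal G^c}\,dX^c,\quad M^2=\int1_{\mathcal G^c}\,dN,\quad M^3=\int Q^\pi dX^c,\quad M^4=\int(H^\pi-H)\cdot dX^c,$$
and $M^5=\varepsilon X^c$. For each $l$, $\limsup_{|\pi|\to0}\|M_T^l\|_2\le C\varepsilon$, with $C$ independent of $\varepsilon$.

Take $\delta\le r/8$. On a given path, take $\pi$ so fine that $H'$ and $Q'$ oscillate by at most $\varepsilon$ on each $I_i$, and $X_i^*\le4\delta$ for $\delta$-small $i$. We claim that, for such $i$,
$$R_i\le C\Big(Z_i^*+\sum_{l=1}^5(M^l)_i^*\Big).\tag{4.2}$$

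Suppose first that $(t_i,t_{i+1}]$ does not meet $\mathcal G$. A continuous local martingale is constant on every interval on which its bracket is constant. So on $I_i$ the increments of $X^c$ and $N$ equal those of $M^1$ and $M^2$. Then (4.2) follows from $R_i\le X_i^*+N_i^*$.

Otherwise, pick $v\in(t_i,t_{i+1}]\cap\mathcal G$. Let $y$ lie in the convex hull of $X(I_i)$, and put $h=y-X_{v-}$. Then $|h|\le2X_i^*\le r$, so
$$|f(y)-f(X_{v-})-H_v\cdot h|\le\varepsilon|h|+|Q_vh|.$$
Since $H_v$ and $Q_v$ are within $2\varepsilon$ of $H'_{t_i}$ and $Q'_{t_i}$,
$$|f(y)-f(X_{v-})-H'_{t_i}\cdot h|\le10\,\varepsilon X_i^*+2\sup_{t\in I_i}|Q'_{t_i}(X_t-X_{t_i})|.$$
Use this for $y=X_{t_i}+\theta(X_t-X_{t_i})$ and for $y=X_{t_i}$, subtract, and write $X=X^c+Z$. This gives (4.2).

By (4.1), (4.2) and Lemma 4.1, $[\![R]\!]\le C\varepsilon$. Let $\varepsilon\to0$. ∎

*Proof of Theorem B.* The process $V=f(X)-f(X_0)-N$ satisfies $V_i^*\le R_i$. So the contribution of the $\delta$-small intervals to $[V,V]^\pi$ vanishes, uniformly in $t$ in probability, as $|\pi|\to0$ and then $\delta\to0$.

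The contribution of the other intervals converges, pathwise and uniformly in $t$, to the sum of $(\Delta V_s)^2$ over the finitely many times $s\le t$ at which $S$ or $A$ jumps by more than $\delta$. Since $\sum(\Delta V)^2\le\sum|\Delta X|^2<\infty$, we get $[V,V]_t=\sum_{s\le t}(\Delta V_s)^2$.

The same splitting, with the Cauchy–Schwarz inequality and the continuity of $N$, gives $[V,N]=0$. Hence $[f(X),f(X)]=\langle N\rangle+\sum(\Delta f(X))^2$. Polarization finishes the proof. ∎

*Proof of the Corollary.* After a cutoff, apply Lemma 4.2 to each $\partial_ju$. Let $N=(N^j)$ be the resulting martingales, and let $R$ be the sum of the remainders. Then
$$\begin{aligned}\Delta_iu(X)-\nabla u(X_{t_i})\cdot\Delta_iX&=\int_0^1\big(\nabla u(X_{t_i}+\theta\Delta_iX)-\nabla u(X_{t_i})\big)\cdot\Delta_iX\,d\theta\\&=\tfrac12\Delta_iN\cdot\Delta_iX+O(R_i|\Delta_iX|).\end{aligned}$$
As $|\pi|\to0$ and then $\delta\to0$, the $\delta$-small intervals contribute
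$$\tfrac12\sum_j\langle N^j,X^{c,j}\rangle=\tfrac12\int\operatorname{tr}(c\,D_c^2u(X))\,dK.$$
The other intervals give the usual jump terms, which are $O(|\Delta X|^2)$ and hence summable. Finally, $\sum\nabla u(X_{t_i})\cdot\Delta_iX$ converges to the stochastic integral. ∎

## 5. Proof of Theorem C

Now $K_t=t$ and $X$ is reduced. We first strengthen (3.1).

**Lemma 5.1.** *Let $F_k$ be as in (3.1), and let $\beta\in L^1(dt\,d\mathbb P)$ be predictable. Put $\gamma_k(t)=\nabla^{c_t}F_k(t,X_t)\cdot\beta_t$. Then $\mathbb E\sup_t|\int_0^t\gamma_k\,ds|\to0$.*

*Proof.* By truncation we may assume that $\beta$ is bounded. The integrals are then uniformly Lipschitz in $t$, so it suffices to treat a fixed $t$. We have
$$\mathbb E\Big(\int_0^t\gamma_k\Big)^2=2\int_0^t\mathbb E\Big[\gamma_k(r)\,\mathbb E\Big(\int_r^t\gamma_k\,\Big|\,\mathcal F_r\Big)\Big]\,dr .$$
It is therefore enough to show, for each $r\in(0,t)$, that the conditional expectation tends to $0$ in $L^1$.

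Suppose not. Pass to a subsequence along which its $L^1$ norm is bounded below and $\|F_k\|_\infty\le3^{-k}$. Let $\chi_k\in\{-1,1\}$ be its sign, and put $\Xi=\sum_{k\ge1}3^{-k}\chi_k$.

Two numbers of this form with different $k$-th digits are at distance at least $3^{-k}$. So $\chi_k=\theta_k(\Xi)$ for some $\theta_k:\mathbb R\to[-1,1]$ with Lipschitz constant at most $2\cdot3^k$.

The process $(X,\Xi\,1_{[r,T]})$ is a reduced Young semimartingale in $\mathbb R^{d+1}$. The functions $F_k(s,x)\theta_k(x')$ have a common Lipschitz constant in $(x,x')$ and tend to $0$ uniformly. Applying (3.1) to them, with $(\beta1_{(r,t]},0)$ in place of $\beta$, gives $\mathbb E[\chi_k\int_r^t\gamma_k]\to0$. This is a contradiction. ∎

*Proof of Theorem C.* By localization, assume that $f$ is bounded, uniformly continuous and $1$-Lipschitz in $x$. Assume also that $N_0=0$ and $\langle N\rangle_T$ is bounded.

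After adjoining an independent Brownian motion, write $X^c=\int\sigma\,dW$, where $\sigma=c^{1/2}$ and $W$ is a $d$-dimensional Brownian motion. Write $d\langle W,N\rangle=\vartheta\,dt$, so that $\int_0^T|\vartheta|^2dt\le\langle N\rangle_T$. With $Y_t=f(t,X_t)$, we prove that
$$\mathbb E\sup_t\Big|[Y,N]^\pi_t-\int_0^t\nabla^{c_s}f(s,X_s)\cdot\sigma_s\vartheta_s\,ds\Big|\longrightarrow0\tag{5.1}$$
as $|\pi|\to0$ along deterministic partitions. The last incomplete interval contributes at most $2\|f\|_\infty\max_iN_i^*$ to $[Y,N]_t^\pi$, so it suffices to consider $t\in\pi$.

**Step 1: smoothing.** Fix $0<\varepsilon<1$. Choose an adapted left-continuous step process $\sigma'$, with finitely many values and deterministic jump times, such that $\mathbb E\int|\sigma-\sigma'|^2dt\le\varepsilon^4$.

Put $h_i=t_{i+1}-t_i$. For a value $\Sigma$ of $\sigma'$ and $t\in(t_i,t_{i+1}]$, define
$$g^{\pi,\Sigma}(t,x)=\mathbb E f\big(t_{i+1},\,x+\sqrt{t_{i+1}-t}\;\Sigma\xi+\varepsilon\sqrt{h_i}\;\xi'\big),$$
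where $\xi,\xi'$ are independent standard Gaussian vectors. On this interval $g=g^{\pi,\Sigma}$ satisfies
$$\partial_tg+\tfrac12\Sigma\Sigma^{\!\top}\!:D^2g=0,\qquad|\nabla g|\le1,\qquad\|D^2g\|\le\frac1{\varepsilon\sqrt{h_i}}.$$
Moreover $g^{\pi,\Sigma}\to f$ uniformly as $|\pi|\to0$.

For $t\in(t_i,t_{i+1}]$ put
$$\sigma_t^\pi=\sigma'_{t_i},\qquad X_t^\pi=X_{t_i}+\sigma'_{t_i}(W_t-W_{t_i}),\qquad H_t^\pi=\nabla g^{\pi,\sigma_t^\pi}(t,X_t^\pi).$$
Let $M^\pi=\int H^\pi\cdot\sigma^\pi dW$ and $U^\pi=\int(\sigma-\sigma^\pi)\,dW$. Since $\sigma^\pi=\sigma'$ outside a set of times of measure $O(|\pi|)$, we have $\limsup\|U_T^\pi\|_2\le\varepsilon^2$.

Itô's formula on $I_i$ gives
$$\Delta_iY=\Delta_iM^\pi+a_i+e_i.$$
Here $a_i=g^{\pi,\sigma'_{t_i}}(t_i+,X_{t_i})-f(t_i,X_{t_i})$ is $\mathcal F_{t_i}$-measurable and tends to $0$ uniformly, and
$$|e_i|\le|\Delta_iZ|+|\Delta_iU^\pi|+\varepsilon\sqrt{d\,h_i}.$$

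**Step 2: error terms.** The partial sums of $a_i\Delta_iN$ form a martingale that tends to $0$ in $L^2$.

By Lemma 4.1 and the continuity of $N$, $\sum|\Delta_iZ||\Delta_iN|\to0$ in probability. These sums are bounded in $L^{4/3}$ by Hölder's inequality, so they tend to $0$ in $L^1$. Hence $\limsup\mathbb E\sum|e_i||\Delta_iN|\le C\varepsilon$, with $C$ independent of $\varepsilon$.

By integration by parts, $[M^\pi,N]^\pi-\langle M^\pi,N\rangle$ is a martingale. Its squared $L^2$ norm is at most
$$C_\varepsilon\,\mathbb E\max_i\big(((M^\pi)_i^*)^2+(N_i^*)^2\big).$$
This tends to $0$, because $N$ is continuous and $\mathbb E\sum_i((M^\pi)_i^*)^4\le C_\varepsilon\sum h_i^2$.

Now $\langle M^\pi,N\rangle=\int H^\pi\cdot\sigma^\pi\vartheta\,ds$, and replacing $\sigma^\pi$ by $\sigma$ costs at most $C\varepsilon^2$ in the limit. So we may replace $[Y,N]^\pi$ in (5.1) by $\int H^\pi\cdot\sigma\vartheta\,ds$, with a limiting error of at most $C\varepsilon$.

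**Step 3: the main term.** Put $\tilde H_t^\pi=\nabla g^{\pi,\sigma'_t}(t,X_t)$. On $(t_i,t_{i+1}]$ we have $|X-X^\pi|\le Z_i^*+(U^\pi)_i^*$. Use the Hessian bound on the $\delta$-small intervals where $\sigma^\pi=\sigma'$, and the bound $|H^\pi-\tilde H^\pi|\le2$ elsewhere. This gives
$$\int_0^T|H^\pi-\tilde H^\pi|^2dt\le\varepsilon^{-2}\,{\textstyle\sum^\delta}\big(Z_i^*+(U^\pi)^*_i\big)^2+o(1),$$
where $o(1)\to0$ pathwise as $|\pi|\to0$.

The left side is at most $4T$. By Lemma 4.1 and (4.1), the upper limit of its expectation is at most $C\varepsilon^2$. Therefore
$$\limsup_{|\pi|\to0}\mathbb E\int|H^\pi-\tilde H^\pi|\,|\sigma\vartheta|\,dt\le C\varepsilon^{1/2}+2\,\mathbb E\int|\sigma\vartheta|\,1_{\{|\sigma\vartheta|>\varepsilon^{-1/2}\}}\,dt .$$

Finally, for each of the finitely many values $\Sigma$, apply Lemma 5.1 to $g^{\pi,\Sigma}-f$ with $\beta=1_{\{\sigma'=\Sigma\}}\sigma\vartheta$. This $\beta$ lies in the range of $c$. By Theorem A, we conclude that
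$$\int_0^t\tilde H^\pi\cdot\sigma\vartheta\,ds\longrightarrow\int_0^t\nabla^{c_s}f(s,X_s)\cdot\sigma_s\vartheta_s\,ds,$$
uniformly in $t$, in $L^1$. Letting $\varepsilon\to0$ proves (5.1), and hence $[V,N]=0$.

**Step 4: regularization.** Let $\pi_\theta$ be the partition of $[0,T]$ with interior points $(\theta+k)h$, $k\ge0$. Then
$$\frac1h\int_0^t(Y_{(s+h)\wedge t}-Y_s)(N_{(s+h)\wedge t}-N_s)\,ds$$
differs from $\int_0^1[Y,N]_t^{\pi_\theta}\,d\theta$ by at most $2\|f\|_\infty\sup_{s\le h}|N_s|$. By (5.1), it has the same limit as $h\to0$. ∎

## 6. Proof of Theorem D

We construct $A$ so that the expected occupation measure of $B+A$ is singular, in the manner of a Riesz product.

**Step 1: construction.** Let $\varepsilon_n=n^{-1/3}$ and $X^0=B$. For positive integers $\lambda_n\ge2n\lambda_{n-1}$, chosen below, put
$$U_t^n=\lambda_n^2\int_{(t-\lambda_n^{-2})^+}^t\sin(\lambda_nX_s^{n-1})\,ds,\qquad X^n=X^{n-1}+\frac{\varepsilon_n}{\lambda_n}U^n .$$
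Let $X=\lim X^n$ and $A=X-B$. Since $|U^n|\le1$ and $|\dot U^n|\le2\lambda_n^2$,
$$|A_{t+h}-A_t|\le2\sum_n\varepsilon_n\min(\lambda_n^{-1},\lambda_nh)=o(\sqrt h).$$
The last step uses the lacunarity of $\lambda_n$ and $\varepsilon_n\to0$. We also have $\lambda_n|X-X^n|\le\varepsilon_n^2$.

Let $\kappa=\frac12\int_0^1e^{-v/2}dv$. Taylor's formula gives
$$\cos(\lambda_nX)=\eta_n-\kappa\varepsilon_n+O(\varepsilon_n^2),$$
where
$$\eta_n=\cos(\lambda_nX^{n-1})-\varepsilon_n\big(U^n\sin(\lambda_nX^{n-1})-\kappa\big).$$

The process $X^{n-1}$ has bounded drift, so it is a Brownian motion under an equivalent measure. Keep it fixed and let $\lambda_n\to\infty$. Scaling and the ergodic theorem for Brownian motion on the circle give $\int_0^t\eta_n\,ds\to0$ in probability for each $t$.

Since $|\eta_n|\le3$, it follows that $\eta_n\to0$ weakly in $L^2(dt\,d\mathbb P)$ as $\lambda_n\to\infty$. Choose $\lambda_n$ so that $|\langle\eta_n,\eta_k\rangle_{L^2}|\le1/n$ for all $k<n$. Then $\|\sum_{n\le N}\eta_n\|_2=O(\sqrt N)$.

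**Step 2: singularity.** Put $F_N(x)=N^{-2/3}\sum_{n\le N}\cos(\lambda_nx)$. By Step 1, $F_N(X)\to-\frac32\kappa$ in $L^2(dt\,d\mathbb P)$. By orthogonality, $F_N\to0$ in $L^2_{\rm loc}(dx)$. So the law $\mu$ of $X$ under $dt\,d\mathbb P$ is singular with respect to Lebesgue measure.

**Step 3: conclusion.** For $\varphi\in L^\infty(\mathbb R)$ put $f_\varphi(x)=\int_0^x\varphi$. The sums $[f_\varphi(X),B]_1^{\pi_l}$ are bounded in $L^2$. Their expectations equal $\int\varphi\,k_l\,dx$, where
$$k_l(x)=\mathbb E\sum_i\Delta_iB\,\big(1_{\{x<X_{t_{i+1}}\}}-1_{\{x<X_{t_i}\}}\big)\in L^1(\mathbb R).$$

Suppose these sums converged in probability for every $\varphi$. Then their expectations would converge too. By weak sequential completeness of $L^1$, the limits would equal $\int\varphi\,k\,dx$ for a single $k\in L^1$.

For $\varphi\in C_c(\mathbb R)$ the sums converge to $\int_0^1\varphi(X_t)\,dt$, because $[X,X]_t=[X,B]_t=t$. Hence $\mu=k\,dx$, which contradicts Step 2. ∎
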